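\documentclass[10pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Prym}{\mathrm{Prym}}

\begin{document}

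\title[Moduli of abelian fivefolds and of Prym curves]{On the moduli space of abelian fivefolds and the rationality of the Prym moduli spaces in genus five and six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space $\cA_5$ of principally polarized abelian fivefolds is birational to the quotient of the Lagrangian Grassmannian $\LG(5,10)$ by the Weyl group $W(E_6)$, acting through its $10$-dimensional irreducible representation. We also prove that the moduli spaces $\cR_6$ and $\cR_5$ of Prym curves of genus six and five are rational.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space $\cR_g$ of Prym curves parametrizes pairs $(C,\eta)$ of a smooth complex curve of genus $g$ and a line bundle of order two. For $g=6$ the Prym map $\cR_6\to\cA_5$ to the moduli space of principally polarized abelian fivefolds has degree $27$, by Donagi and Smith \cite{DS}. Donagi \cite{Don92} showed that its monodromy group is $W(E_6)$, acting as it does on the lines of a cubic surface. Both spaces are unirational \cite{Don84}, \cite{MM}, \cite{Ver84}, and $\cA_5$ is the last unirational member of the series $\cA_g$ \cite{Mum83}, \cite{DSS}. The space $\cR_g$ is known to be rational for $g\le 4$ \cite{Cat}, \cite{Dol}, and unirational for $g=5$ \cite{ILS}, \cite{Ver08}.

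Here we determine the function field of $\cA_5$, that is, the field of Siegel modular functions of degree five. The $10$-dimensional irreducible representation of $W(E_6)$ preserves a symplectic form up to sign, so $W(E_6)$ acts on the Lagrangian Grassmannian $\LG(5,10)$. We show in Theorem \ref{tMain} that the Prym map is birationally equivalent to the projection
\[
\LG(5,10)/W(D_5)\longrightarrow \LG(5,10)/W(E_6).
\]
Thus the quotient of the Siegel half space by $\mathrm{Sp}_{10}(\ZZ)$ is birational to the quotient of its compact dual by a finite group. It follows that $\cA_5$ is birationally ruled and that $\cA_5\times\PP^5$ is rational. We do not decide whether $\cA_5$ itself is rational. We do prove the rationality of $\cR_6$ (Theorem \ref{tR6}) and, by a separate argument, of $\cR_5$ (Theorem \ref{tR5}).

Like the L\"uroth quartics, whose moduli space was shown to be rational by B\"ohning and von Bothmer \cite{BvB}, our curves come with a special symmetric determinantal equation. We write them as Lagrangian degeneracy loci, in the sense of \cite{EPW}, on the quintic del Pezzo surface, which Shepherd-Barron \cite{SB} used to prove that $\mathcal{M}_6$ is rational. The closest earlier work is that of Farkas and Verra \cite{FV}, who dominate $\cR_6$ by a $15$-dimensional linear system of four-nodal conic bundles, and of Verra \cite{Ver20}, who relates these to the Igusa quartic and describes the cover of $\cA_5$ of degree $36$ given by the double-sixes; see also \cite{CKS}. We use the same conic bundles. The new point is that an affine part of their parameter space is a big cell of $\LG(5,10)$, and that on this compactification the whole monodromy group acts by automorphisms. For a description of $\mathcal{M}_8$ as a finite quotient of an orthogonal Grassmannian, see R\'{\i}os Ortiz \cite{RO}.

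\section{Lagrangian subspaces and Prym curves of genus six}

All quotients are taken in the birational sense, and $\PP(\cdot)$ is the space of lines. We will use the \emph{no-name lemma}: if a linear algebraic group $H$ acts generically freely on $B$, then an $H$-linearized vector bundle on $B$ descends to a vector bundle over a dense open subset of $B/H$.

Let $S$ be the blow-up of $\PP^2$ in four points $u_1,\dots,u_4$ in general position, with exceptional curves $E_1,\dots,E_4$ and class of a line $h$. It carries five pencils of conics,
\[
f_i=h-E_i\quad (i\le 4),\qquad f_5=2h-E_1-\dots-E_4,
\]
which are permuted by $\mathrm{Aut}(S)=\fS_5$ in the natural way. One has $\sum f_i=-2K_S$, $f_i\cdot f_j=1$ for $i\neq j$, and
\begin{gather}\label{vanishing}
H^0(\cO(-f_i))=H^1(\cO(-f_i))=0,\qquad H^0(\cO(f_i-f_j))=0\quad(i\ne j).
\end{gather}
The smooth members of $|-2K_S|\simeq\PP^{15}$ are connected curves of genus $6$. A general canonical curve of genus $6$ is a quadric section of a unique quintic del Pezzo surface, see \cite{SB}. Hence an isomorphism between two general members of $|-2K_S|$ is induced by an automorphism of $S$.

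Choose a symplectic form $\omega_i$ on each of the planes $R_i=H^0(\cO(f_i))^{\vee}$, and let $\ell_i=\cO(-f_i)\subset R_i\otimes\cO_S$ be the tautological subbundle. Put
\[
R=\bigoplus_{i=1}^5R_i,\qquad \omega=\sum_{i=1}^5\omega_i,\qquad \Lambda=\bigoplus_{i=1}^5\ell_i\subset R\otimes\cO_S .
\]
Each fibre $\Lambda_s$ is a Lagrangian subspace of $R$. We write $\LG$ for the $15$-dimensional Grassmannian of all Lagrangian subspaces of $R$.

\begin{definition}\label{dCurve}
For $L\in\LG$ let $\varphi_L:\Lambda\to (R/L)\otimes\cO_S$ be the natural map. We denote by $C_L$ the zero scheme of $\det\varphi_L\in H^0(\cO(-2K_S))$, and by $\cN_L$ the cokernel of $\varphi_L$.

We denote by $\Gamma\subset\mathrm{PSp}(R)$ the image of the group of those $g\in\mathrm{Sp}(R)$ for which there is a $\sigma\in\mathrm{Aut}(S)$ with $g(\Lambda_s)=\Lambda_{\sigma(s)}$ for all $s\in S$.
\end{definition}

By (\ref{vanishing}), the isomorphism $\Lambda\to\sigma^*\Lambda$ given by such a $g$ permutes the five summands. Since the fibres of $\ell_i$ span $R_i$, the map $g$ permutes the planes $R_i$, and if $\sigma=1$ it acts on each of them by a sign. Conversely every $\sigma$ occurs, because the isomorphisms $\PP(R_i)\to\PP(R_{\sigma(i)})$ which it induces lift to symplectic maps. So there is an exact sequence
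\[
1\to\Sigma\to\Gamma\to\fS_5\to1,\qquad \Sigma=\{\pm1\}^5/\{\pm1\},
\]
and $|\Gamma|=1920$.

\begin{proposition}\label{pModel}
For general $L$ the curve $C_L$ is smooth and $\eta_L=\cN_L\otimes K_{C_L}^{-1}$ is a line bundle of order two. The assignment $L\mapsto(C_L,\eta_L)$ induces a birational map $\LG/\Gamma\dashrightarrow\cR_6$.
\end{proposition}

\begin{proof}
The Lagrangians meeting $L$ nontrivially form a divisor in $\LG$, locally given by the determinant of a symmetric matrix. It is smooth away from the locus where the intersection has dimension at least two, which has codimension three in $\LG$. Apply Kleiman's transversality theorem to $S\to\LG$, $s\mapsto\Lambda_s$. For general $L$ we find that $C=C_L$ is a smooth curve along which $\varphi_L$ has corank one. Hence $\cN=\cN_L$ is a line bundle on $C$, and we have an exact sequence
\[
0\to\cK\to\Lambda|_C\to(R/L)\otimes\cO_C\to\cN\to0
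\]
with $\cK_s=\Lambda_s\cap L$ and $\cN_s=R/(\Lambda_s+L)$. The form $\omega$ identifies $\cK$ with $\cN^{-1}$. Taking determinants gives $\cN^2\simeq\cO_C(-2K_S)\simeq K_C^2$. By (\ref{vanishing}) the space $H^0(\cN)=R/L$ has dimension $5$, so $\cN\not\simeq K_C$. We get a rational map $\LG\dashrightarrow\cR_6$, which is $\Gamma$-invariant by construction.

\smallskip
CLAIM: If $C_L=C_{L'}$ is a smooth curve and $\cN_L\simeq\cN_{L'}$, then $L'\in\Sigma\cdot L$.
\smallskip

Indeed, an isomorphism $\cN_L\to\cN_{L'}$ gives an isomorphism $b:R/L\to R/L'$ on global sections, and then an automorphism $a$ of $\Lambda$ with $\varphi_{L'}a=b\varphi_L$. By (\ref{vanishing}), $a$ is a scalar $a_i$ on each $\ell_i$. Let $a$ act on $R_i$ by the same scalar. Since the $\Lambda_s$ span $R$, we obtain $L'=aL$. As $L'$ is isotropic, $\omega(a^2x,y)=\omega(ax,ay)=0$ for $x,y\in L$, whence $a^2L=L$. Suppose that $a^2$ is not a scalar. Then there is a nontrivial partition $I\sqcup J$ of $\{1,\dots,5\}$ such that $L$ is the sum of Lagrangian subspaces of $\bigoplus_I R_i$ and $\bigoplus_JR_i$. The map $\varphi_L$ is then block diagonal and $C_L$ is reducible, a contradiction. So $a$ is proportional to an element of $\{\pm1\}^5$, which proves the Claim.

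By the Claim, $L\mapsto C_L$ is generically finite, hence dominates $|-2K_S|$. If two general Lagrangians give isomorphic Prym curves, the isomorphism is therefore induced by some $\sigma\in\mathrm{Aut}(S)$. Lifting $\sigma$ to $\Gamma$ and using the Claim again, we see that they lie in one $\Gamma$-orbit. Thus $\LG/\Gamma\dashrightarrow\cR_6$ is generically injective. It is birational because $\cR_6$ is irreducible of dimension $15$.
\end{proof}

\begin{theorem}\label{tR6}
The space $\cR_6$ is rational.
\end{theorem}

\begin{proof}
We first describe $\LG/\Sigma$. Throughout, $\{i,j,k,l,m\}=\{1,\dots,5\}$. Choose symplectic coordinates $(s_i,t_i)$ on $R_i$, so that a general $L$ is given by $t=Qs$ with $Q$ a symmetric matrix. A vector of $L$ lies in $R_1\oplus R_2\oplus R_3$ if and only if $s_4=s_5=0$ and $(s_1,s_2,s_3)$ is annihilated by the rows $(Q_{41},Q_{42},Q_{43})$ and $(Q_{51},Q_{52},Q_{53})$. Hence for general $L$ and each triple $I=\{i,j,k\}$, the intersection $L\cap(R_i\oplus R_j\oplus R_k)$ is spanned by one vector
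\[
x_I=x_I^{i}+x_I^{j}+x_I^{k},
\]
whose three components are nonzero. Let $p_{i,jk}=[x_I^i]\in\PP(R_i)$. The relation $\omega(x_{ijk},x_{ilm})=0$ says that
\[
p_{i,jk}=p_{i,lm}.
\]
This is a form of Segre's classical theorem on five associated lines in $\PP^4$. So the point depends only on the double transposition $\tau=(jk)(lm)$, and we call it $p_\tau$. Writing $i(\tau)$ for the letter fixed by $\tau$, we get a $\Gamma$-equivariant map
\[
\psi:\LG\dashrightarrow\prod_\tau\PP(R_{i(\tau)})\simeq(\PP^1)^{15},\qquad L\mapsto(p_\tau)_\tau,
\]
where $\Sigma$ acts trivially on the target.

For general $L$ the three points $p_\tau$ on each line $\PP(R_i)$ are distinct. By symmetry it is enough to compare $p_{1,23}$ and $p_{1,24}$. If $Q_{14}=Q_{15}=0$ and $Q$ is otherwise general, their coordinates $t_1/s_1$ are
\[
Q_{11}\qquad\text{and}\qquad Q_{11}-\frac{Q_{12}Q_{13}Q_{45}}{Q_{23}Q_{45}-Q_{25}Q_{34}},
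\]
which are different. It follows that $x_{123},x_{124},x_{234},x_{235},x_{345}$ form a basis of a general $L$: in a linear relation, look first at the component in $R_1$ and then at the component in $R_2$.

Now let $L,L'$ be general with $\psi(L)=\psi(L')$. Then $x'_I=\sum_{i\in I}c_{I,i}\,x_I^i$ with nonzero constants $c_{I,i}$. For $I=\{i,j,k\}$ and $J=\{i,j,l\}$ put $w_i=\omega(x_I^i,x_J^i)$ and $w_j=\omega(x_I^j,x_J^j)$. These numbers are nonzero by the preceding paragraph, and the isotropy of $L$ and $L'$ gives
\[
w_i+w_j=0,\qquad c_{I,i}c_{J,i}\,w_i+c_{I,j}c_{J,j}\,w_j=0.
\]
Hence, for fixed $i,j$, the ratios $r_k=c_{ijk,i}/c_{ijk,j}$ satisfy $r_kr_l=r_kr_m=r_lr_m=1$. They are therefore all equal to one sign $\epsilon_{ij}$. By definition $\epsilon_{ij}\epsilon_{jk}\epsilon_{ki}=1$, so $\epsilon_{ij}=\epsilon_i\epsilon_j$ for some $\epsilon\in\{\pm1\}^5$. Then each $x'_I$ is proportional to $\epsilon x_I$, and $L'=\epsilon L$. Comparing dimensions, we conclude that $\psi$ induces an $\fS_5$-equivariant birational map from $\LG/\Sigma$ to $(\PP^1)^{15}$.

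It remains to linearize the action of $\fS_5$. The ten lines on $S$ can be labelled $D_{jk}$, where $D_{jk}\cdot f_i=1$ exactly for $i\in\{j,k\}$. The singular fibres of $S\to\PP(R_i)$ are the three divisors $D_{jk}+D_{lm}$. So each $\tau$ determines a point $b_\tau\in\PP(R_{i(\tau)})$, equivariantly for $\fS_5$. The alternating group $\mathfrak{A}_4$ permutes its three double transpositions cyclically. We can therefore order the three points $b_\tau$ on each $\PP(R_i)$ cyclically, in such a way that even permutations preserve these orders and odd permutations reverse them. On the factor with index $\tau$, let $z_\tau$ be the coordinate which takes the values $\infty,1,-1$ at $b_\tau$, its successor and its predecessor. Then
\[
\sigma\cdot z_\tau=\mathrm{sgn}(\sigma)\,z_{\sigma\tau\sigma^{-1}}\qquad(\sigma\in\fS_5).
\]
The five sums $y_i=\sum_{i(\tau)=i}z_\tau$ span a faithful subrepresentation. By the no-name lemma and Proposition \ref{pModel}, $\CC(\cR_6)$ is purely transcendental over $\CC(y_1,\dots,y_5)^{\fS_5}$. Let $e=\sum y_i$. The functions $y_i/e$ are permuted without signs; let $\delta$ be their Vandermonde determinant. Then $e\delta$ is invariant, and the field of invariants is generated by $e\delta$ and the four nonconstant elementary symmetric functions of the $y_i/e$. So it is rational.
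\end{proof}

\section{Conic bundles and abelian fivefolds}

We now look for an automorphism of $\LG$ which does not belong to $\Gamma$ but preserves the Prym variety. It will come from exchanging the factors of $\PP^2\times\PP^2$, the ambient space of the conic bundles of \cite{FV}.

Represent $u_1,u_2,u_3$ by the standard basis of $\CC^3$ and $u_4$ by $(1,1,1)$. Let $V$ be the $5$-dimensional space of bilinear forms $\xi$ on $\CC^3$ with $\xi(u_i,u_i)=0$ for $i\le4$. The symmetric ones form the pencil $P\subset V$ of conics through the four points. It has the basis $c,c'$ with
\[
c(x,x)=x_1x_2-x_2x_3,\qquad c'(x,x)=x_1x_3-x_2x_3 .
\]
We write $x\otimes y\in V^\vee$ for evaluation at $(x,y)$. The kernel of $\CC^3\otimes\CC^3\to V^\vee$ is spanned by the $u_i\otimes u_i$, so it consists of the symmetric tensors annihilated by $P$. In particular $y\mapsto x\otimes y$ is injective if $[x]$ is not one of the four points. Moreover
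\begin{gather}\label{independent}
w\otimes u_1,\quad u_1\otimes u_2,\quad u_1\otimes u_3\quad\text{are independent in $V^\vee$ for } 0\ne w\in\langle u_2,u_3\rangle .
\end{gather}
Indeed, a symmetric combination of these tensors is a multiple of $w\otimes u_1+u_1\otimes w$, on which $c$ and $c'$ take the values $w_2$ and $w_3$.

\begin{definition}\label{dLambda}
We give $V^\vee\oplus V$ the symplectic form
\[
\omega'\big((v,\xi),(v',\xi')\big)=\xi'(v)-\xi(v').
\]
For $[x]\in\PP^2\setminus\{u_1,\dots,u_4\}$ let $\gamma_x=c(x,x)\,c'-c'(x,x)\,c$ be the member of $P$ through $x$, and put
\[
\Lambda'_x=\{\,(x\otimes y,\ \xi)\ :\ y\in\CC^3,\ \xi\in V,\ \xi(x,\cdot)=\gamma_x(y,\cdot)\,\}.
\]
\end{definition}

This subspace depends only on $[x]$. It has dimension $3+2$, and it is Lagrangian because $\gamma_x$ is symmetric.

\begin{lemma}\label{lIdentification}
There is a symplectic isomorphism $R\simeq V^\vee\oplus V$ which takes $\Lambda_x$ to $\Lambda'_x$ for all $[x]\in\PP^2\setminus\{u_1,\dots,u_4\}$.
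\end{lemma}

\begin{proof}
We construct linear maps $j_i:R_i\to V^\vee\oplus V$ with $j_i(\ell_{i,x})\subset\Lambda'_x$ and $j_i^*\omega'\ne0$.

We have $R_1=\CC^3/\langle u_1\rangle$, and $\ell_{1,x}$ is spanned by the class of $x$. The forms
\[
\beta_2=x_1y_3+x_3y_2-2x_3y_1,\qquad \beta_3=-x_1y_2-x_2y_3+2x_2y_1
\]
lie in $V$, and
\[
x_2\beta_2(x,y)+x_3\beta_3(x,y)=(x_1x_2-x_2x_3)y_3-(x_1x_3-x_2x_3)y_2=2\gamma_x(u_1,y).
\]
So the linear map
\[
j_1(x)=\big(x\otimes u_1,\ \tfrac12(x_2\beta_2+x_3\beta_3)\big)
\]
kills $u_1$ and sends $x$ into $\Lambda'_x$. Also
\[
\omega'(j_1(u_2),j_1(u_3))=\tfrac12\beta_3(u_2,u_1)-\tfrac12\beta_2(u_3,u_1)=2.
\]
A linear change of coordinates permuting the four points preserves $V$ and $P$, and a change of basis of $P$ only multiplies $\gamma_x$ by a constant. Hence we obtain $j_2,j_3,j_4$ in the same way, with first component $x\mapsto x\otimes u_i$.

For $i=5$, let $[\ ,\ ]$ be the skew form on $P$ with $[c,c']=1$. Then $d(x,x)=[d,\gamma_x]$ for $d\in P$. This identifies $R_5=P^\vee$ with $P$, and $\ell_{5,x}$ with the span of $\gamma_x$. Denoting by $\xi^+\in P$ the symmetric part of $\xi\in V$, put
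\[
j_5(d)=\big(\xi\mapsto[\xi^+,d],\ d\big).
\]
Then $j_5(\gamma_x)=(x\otimes x,\gamma_x)\in\Lambda'_x$ and $\omega'(j_5(c),j_5(c'))=-2$.

For $i\ne k$ the lines $j_i(\ell_{i,x})$ and $j_k(\ell_{k,x})$ are orthogonal, since both lie in $\Lambda'_x$. The map $S\to\PP(R_i)\times\PP(R_k)$ is dominant, so $j_i(R_i)$ and $j_k(R_k)$ are orthogonal. Rescale the $j_i$ so that $j_i^*\omega'=\omega_i$. Their sum is then symplectic, hence an isomorphism, and it takes $\Lambda_x$ onto $\Lambda'_x$.
\end{proof}

From now on $R=V^\vee\oplus V$, and $\pr$ is the projection to $V^\vee$. A symmetric bilinear form $q\in\Sym^2V$ on $V^\vee$ has a graph $L_q=\{(v,q(v,\cdot))\}$, and these graphs fill a dense open subset of $\LG$. Let $X_q\subset\PP^2\times\PP^2$ be the hypersurface of bidegree $(2,2)$ with equation
\begin{gather}\label{threefold}
c(x,x)\,c'(y,y)-c'(x,x)\,c(y,y)=q(x\otimes y,\,x\otimes y).
\end{gather}
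It is integral for $q=0$, hence for general $q$.

We will use the theorem of Mumford and Beauville on conic bundles. Let a smooth projective threefold be a conic bundle over a smooth rational surface, with smooth connected discriminant curve. Suppose that the \'etale double cover parametrizing the components of the singular fibres is nontrivial. Then the intermediate Jacobian of the threefold is the Prym variety of this cover, as a principally polarized abelian variety. See \cite[Th\'eor\`eme 2.1]{Bea} for the plane, and \cite{Bel}, \cite{Pro} for other rational surfaces.

\begin{proposition}\label{pConic}
For general $q$ the threefold $X_q$ has a smooth projective model whose intermediate Jacobian is $\Prym(C_{L_q},\eta_{L_q})$.
\end{proposition}

\begin{proof}
The space $\cF_s=\pr(\Lambda_s)$ equals $x\otimes\CC^3$ if $s=[x]$ is not on an exceptional curve. So it has dimension at most three for every $s$. If $s\in E_1$ is the direction of $w\in\langle u_2,u_3\rangle$, then $\pr(\ell_{1,s})$, $\pr(\ell_{2,s})$, $\pr(\ell_{3,s})$ are spanned by the three vectors in (\ref{independent}). The other exceptional curves are treated alike. Hence $\cF\subset V^\vee\otimes\cO_S$ is a subbundle of rank three. As $\Lambda$ is Lagrangian, there is an exact sequence
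\[
0\to\cF^\perp\to\Lambda\to\cF\to0,
\]
where $\cF^\perp\subset V\otimes\cO_S$ is the annihilator. It gives $(\det\cF)^2=\det\Lambda$, so $\det\cF=\cO(K_S)$.

The rule $\Phi(v,v')=\xi(v')$, for $(v,\xi)\in\Lambda_s$ and $v'\in\cF_s$, defines a symmetric bilinear form on $\cF$ with values in $\cO_S$. Let $\widetilde X_q\subset\PP(\cF)$ be the conic bundle defined by $\Phi-q|_{\cF}$. Since $\Phi(x\otimes y,x\otimes y)=\gamma_x(y,y)$ is the left hand side of (\ref{threefold}), $\widetilde X_q$ and $X_q$ agree over $\PP^2\setminus\{u_1,\dots,u_4\}$.

The kernel of $\Phi-q$ on $\cF_s$ is the isomorphic image of $\Lambda_s\cap L_q$ under $\pr$. So the discriminant is a member of $|-2K_S|$ supported on the smooth connected curve $C=C_{L_q}$, and therefore equals $C$. In particular $\widetilde X_q$ is smooth. The components of the singular fibres correspond to the isotropic lines in $\cF|_C/\cK$, where $\cK\simeq\cN_{L_q}^{-1}$ is the kernel bundle. This quotient is a bundle of rank two with a nondegenerate $\cO_C$-valued quadratic form. The double cover of its isotropic lines is the one associated with the $2$-torsion line bundle
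\[
\det(\cF|_C/\cK)=\cO_C(K_S)\otimes\cN_{L_q}=\eta_{L_q}.
\]
The theorem quoted above now applies.
\end{proof}

Let $T$ denote transposition, acting on $V$ and on $V^\vee$, and put
\[
\iota(v,\xi)=(Tv,-T\xi).
\]
This involution changes the sign of $\omega$. So $\sqrt{-1}\,\iota$ is symplectic, and $\iota$ defines an element of $\mathrm{PSp}(R)$.

\begin{corollary}\label{cIota}
The map $\LG\dashrightarrow\cA_5$, $L\mapsto\Prym(C_L,\eta_L)$, is invariant under $\iota$, and $\iota\notin\Gamma$.
\end{corollary}

\begin{proof}
We have $\iota(L_q)=L_{q'}$ with $q'(v,v')=-q(Tv,Tv')$. The left hand side of (\ref{threefold}) is antisymmetric in $x$ and $y$, so exchanging the factors maps $X_q$ onto $X_{q'}$. Thus $\widetilde X_q$ and $\widetilde X_{q'}$ are birational. By Clemens and Griffiths \cite[\S3]{CG}, their intermediate Jacobians have the same indecomposable principally polarized factors, apart from Jacobians of curves. The Prym map is dominant, so by Propositions \ref{pModel} and \ref{pConic} both intermediate Jacobians are general points of $\cA_5$ when $q$ is general. They are then indecomposable and not Jacobians, hence isomorphic.

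If $\iota$ were in $\Gamma$, it would permute the $R_i$, and $T$ would permute the spaces $\pr(R_i)$. The natural map $V^\vee\to\bigwedge^2\CC^3$ sends $\pr(R_i)=\CC^3\otimes u_i$ onto $u_i\wedge\CC^3$ for $i\le4$, and sends $\pr(R_5)$ to zero. So $T\pr(R_1)=u_1\otimes\CC^3$ could only be $\pr(R_1)$. This contradicts (\ref{independent}).
\end{proof}

We can now identify the Prym map.

\begin{theorem}\label{tMain}
Let $G\subset\mathrm{PSp}(R)$ be the group generated by $\Gamma$ and $\iota$.
\begin{enumerate}
\item The map $L\mapsto\Prym(C_L,\eta_L)$ induces a birational map $\LG/G\dashrightarrow\cA_5$, and $\CC(\LG)$ is the Galois closure of $\CC(\cR_6)$ over $\CC(\cA_5)$. In particular $G\simeq W(E_6)$ and $\Gamma\simeq W(D_5)$.
\item The projective action of $G$ on $R$ lifts to the irreducible representation of $W(E_6)$ of dimension $10$. Up to a factor, $\omega$ is the only skew form on $R$ invariant under the subgroup of index two.
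\end{enumerate}
Thus $\cA_5$ is birational to $\LG(5,10)/W(E_6)$.
\end{theorem}

\begin{proof}
By Proposition \ref{pModel} and \cite{DS} we have field extensions
\[
\CC(\cA_5)\subset\CC(\cR_6)=\CC(\LG)^\Gamma\subset\CC(\LG)
\]
of degrees $27$ and $1920$. The group $G$ acts faithfully on $\CC(\LG)$. By Corollary \ref{cIota} it fixes $\CC(\cA_5)$, so it is finite, and it is strictly larger than $\Gamma$. Hence
\[
\CC(\cA_5)\subset\CC(\LG)^G\subsetneq\CC(\cR_6).
\]
By \cite[Theorem 4.2]{Don92} the monodromy group of the Prym map is $W(E_6)$ in its action on the $27$ lines. This action is primitive, with stabilizer $W(D_5)$, so there is no field strictly between $\CC(\cA_5)$ and $\CC(\cR_6)$. Therefore $\CC(\LG)^G=\CC(\cA_5)$. The Galois extension $\CC(\LG)$ of $\CC(\cA_5)$ contains the Galois closure of $\CC(\cR_6)$, and both have degree $27\cdot1920=|W(E_6)|$. This proves (1).

Let $G^+$ be the simple subgroup of index two, of order $25920$. We use the following facts from \cite{Atlas}. The Schur multiplier of $G^+$ has order two, and the faithful irreducible representations of its nonsplit double cover have dimension $4$ or at least $20$. The irreducible representations of $G^+$ of dimension at most $10$ are two orthogonal ones, of dimensions $1$ and $6$, a dual pair $U,U^\vee$ of dimension $5$, and a dual pair of dimension $10$. Conjugation by an element of $G\setminus G^+$ exchanges $U$ and $U^\vee$.

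As $10$ is not a multiple of $4$, the preimage of $G^+$ in $\mathrm{Sp}(R)$ is the split extension. Its commutator subgroup is a lift of $G^+$. In a symplectic representation the orthogonal constituents have even multiplicity, and dual constituents have equal multiplicity. The only nontrivial possibility is
\begin{gather}\label{splitting}
R=U\oplus U^\vee .
\end{gather}
This representation has a unique invariant skew form up to a factor, and both summands are Lagrangian. Lift a reflection $r\in G$ to an involution in $\mathrm{GL}(R)$. It normalizes the lift of $G^+$, so we obtain a linear representation of $G=G^+\rtimes\langle r\rangle$. Since $r$ exchanges the summands in (\ref{splitting}), the representation is irreducible. Finally, $W(E_6)$ has only one irreducible representation of dimension $10$.
\end{proof}

\begin{remark}
The hypersurfaces (\ref{threefold}) are singular at the four points $(u_i,u_i)$, and they form an affine chart of the linear system of \cite{FV}. So the parametrization of $\cA_5$ by that system is birationally a Galois cover. Its group acts on the symmetric matrix $q$ by transformations $q\mapsto(Aq+B)(Cq+D)^{-1}$.
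\end{remark}

\begin{corollary}\label{cRuled}
The space $\cA_5$ is birational to $Y\times\PP^1$ for a variety $Y$, and $\cA_5\times\PP^5$ is rational.
\end{corollary}

\begin{proof}
Using (\ref{splitting}), write a general Lagrangian as the graph of a nondegenerate symmetric map $Q:U\to U^\vee$. The group $G^+$ acts linearly on $Q$ and, being perfect, fixes $\det Q$. A reflection $r$ acts by $Q\mapsto AQ^{-1}B$ with constant matrices $A,B$. Let $K$ be the field of $G^+$-invariant functions on $\PP(\Sym^2U^\vee)$. Inversion of matrices is not a projective linear map, so $r$ acts nontrivially on $K$. Choose $0\neq\delta\in K$ with $r(\delta)=-\delta$.

By the no-name lemma there is a nonzero $G^+$-invariant rational function $u$ of $Q$ which is homogeneous of degree $1$. Then $r(u)$ has degree $-1$, and
\[
v=\det Q\cdot\big(r(u)/u\big)^2
\]
has degree $1$, so $\CC(\LG)^{G^+}=K(v)$. The product $v\cdot r(v)$ is constant, and after rescaling $v$ it equals $1$. Then $w=\delta(v-1)/(v+1)$ is fixed by $r$, and $\CC(\cA_5)=K^{\langle r\rangle}(w)$.

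For the second assertion let $\PP^5$ be the projectivized reflection representation. The group $G$ acts faithfully on it, and the quotient is a weighted projective space. By the no-name lemma, $(\LG\times\PP^5)/G$ is birational to $\cA_5\times\PP^5$. By the same lemma, $R$ descends to a vector space over $\CC(\PP^5/G)$, and $\omega$ to a symplectic form on it with values in a one-dimensional space. The generic fibre of $(\LG\times\PP^5)/G\to\PP^5/G$ is the corresponding Lagrangian Grassmannian. It is rational because symplectic bases exist over every field.
\end{proof}

\section{Contact conics and Prym curves of genus five}

A general canonical curve $C$ of genus five is the base locus of a net of quadrics in $\PP^4$. The singular members of the net form a general plane quintic $\Delta$, and they all have rank four. Their rulings define a point $\nu$ of order two on the Jacobian of $\Delta$, with
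\[
h^0(\cO_\Delta(1)\otimes\nu)=0,\qquad JC\simeq\Prym(\Delta,\nu).
\]
By Mumford \cite[\S3]{Mum74} this gives a canonical identification $JC[2]\simeq\nu^\perp/\langle\nu\rangle$, where $\perp$ refers to the Weil pairing. For these facts see \cite{DS} and \cite[\S5]{Don92}. The passage from $\eta$ to an odd theta characteristic of $\Delta$ in the next lemma is taken from Donagi's study of the fibres of $\cR_5\to\cA_4$.

\begin{definition}
A \emph{contact conic} of $\Delta$ is a smooth conic $Z$ with $Z\cdot\Delta=2D$ for a reduced divisor $D$.
\end{definition}

\begin{lemma}\label{lContact}
A general $(C,\eta)\in\cR_5$ determines a contact conic $Z$ of $\Delta$, and $\eta$ can be recovered from $C$ and $Z$.
\end{lemma}

\begin{proof}
Let $\mu$ and $\mu\otimes\nu$ be the preimages of $\eta$ in $\nu^\perp$. The Riemann--Mumford relation for the theta characteristic $\cO_\Delta(1)$ reads
\[
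3+0+h^0(\mu(1))+h^0((\mu\otimes\nu)(1))\equiv0\pmod2 .
\]
So exactly one of $\mu(1)$ and $(\mu\otimes\nu)(1)$ is odd; call it $\theta$. It differs from $\cO_\Delta(1)$, which is the only $g^2_5$, so $h^0(\theta)=1$. If $D$ is its effective divisor, then $2D$ is cut out by a unique conic $Z$. This conic determines $\theta$, hence $\eta$. It is not a double line because $\theta\not\simeq\cO_\Delta(1)$.

The other degenerate cases are excluded by counting parameters in the space $\PP^{20}$ of quintics. The quintic forms with a given restriction to $Z$ depend on $10$ parameters. If $Z$ is smooth and $D$ is not reduced, we get at most $5+4+10=19$ parameters. If $Z$ consists of two lines meeting at $o$, each line cuts out $o$ plus twice a divisor of degree two. Allowing for the relative scale of the equation on the two lines, we get at most $4+4+1+10=19$ parameters.
\end{proof}

\begin{theorem}\label{tR5}
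The space $\cR_5$ is rational.
\end{theorem}

\begin{proof}
Let $(C,\eta)$ be general and choose an isomorphism $\PP^1\simeq Z$. The net of quadrics restricts to a symmetric $5\times5$ matrix $M$ of binary quadratic forms, which we regard as an $\cO$-valued quadratic form on $\cO_{\PP^1}(-1)^5$. Its determinant has five double zeros $t_1,\dots,t_5$, and at each of them $M$ has corank one. Locally at $t_i$, the form is thus the sum of a unimodular form of rank four and a form of rank one vanishing to order two. Hence $\cO(-1)^5$ is contained in a unique bundle $\cV$ of rank five on which $M$ extends to an everywhere nondegenerate form $\langle\ ,\ \rangle$. The quotient $\cV/\cO(-1)^5$ has length one at each $t_i$. So there are points $[v_i]\in\PP(\cV_{t_i})$ such that $\cO(-1)^5$ consists of the local sections whose value at $t_i$ is orthogonal to $v_i$.

The orthogonal bundle $\cV$ and the unordered five points $[v_i]\in\PP(\cV)$ determine $M$, hence the net and $Z$. By Lemma \ref{lContact}, two general Prym curves are isomorphic if and only if these data are isomorphic, where automorphisms of $\PP^1$ are allowed.

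The bundle $\cV$ is self-dual and all its summands have degree at least $-1$. Therefore
\[
\cV\simeq\cO(1)^a\oplus\cO^{5-2a}\oplus\cO(-1)^a,\qquad a\in\{0,1,2\},
\]
and $a$ is constant on a dense open subset of $\cR_5$. By Grothendieck \cite{Gro}, the orthogonal structure on $\cV$ is unique up to isomorphism. Let $H$ be the group of isometries of $\cV$ covering elements of $\mathrm{SL}_2(\CC)$. Its dimension $3+h^0(\bigwedge^2\cV)$ equals $13,13,14$ for $a=0,1,2$. It acts on the irreducible $25$-dimensional variety $\Sym^5\PP(\cV)$. The configurations we obtain have finite stabilizers, since $C$ and the five-pointed line have finite automorphism groups. So they sweep out a subset of dimension $12+\dim H$. This excludes $a=2$, and shows that $\cR_5$ is birational to $\Sym^5\PP(\cV)/H$ with $a=0$ or $a=1$. We prove that both of these quotients are rational. Recall that $\fS_5$ acts faithfully on $\mathcal{M}_{0,5}=(\PP^1)^5/\mathrm{PGL}_2(\CC)$, and that the surface $\mathcal{M}_{0,5}/\fS_5$ is rational by Castelnuovo's theorem.

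\smallskip
\emph{The case $a=0$.} The quotient is
\[
\big(\mathcal{M}_{0,5}\times(\PP^4)^5/\mathrm{O}_5(\CC)\big)/\fS_5 .
\]
Normalize $\langle v_i,v_i\rangle=1$ and put $g_{ij}=\langle v_i,v_j\rangle$. Then $(\PP^4)^5/\mathrm{O}_5(\CC)$ is the quotient of the space $\CC^{10}$ of the $g_{ij}$ by the sign changes $g_{ij}\mapsto\epsilon_i\epsilon_jg_{ij}$. The invariant Laurent monomials form a lattice of index $16$ in $\ZZ^{10}$. It contains $g_{ij}^2$ and $h_{ijk}=g_{ij}g_{jk}g_{ki}$, of degrees two and three. So its part of degree zero also has index $16$ in the lattice $\ZZ^{10}_0$ of all monomials of degree zero.

The endomorphism of $\ZZ^{10}$ sending $g_{lm}$ to the complementary $h_{ijk}$ is the adjacency matrix of the Petersen graph. Its eigenvalues on $\ZZ^{10}_0$ are $1$ and $-2$, with multiplicities five and four. Hence the image of $\ZZ^{10}_0$ has index $16$, and the ratios of the $h_{ijk}$ generate all invariant monomials of degree zero. The field of invariants is generated by these ratios together with the function $\sum h_{ijk}/\sum g_{ij}^2$, which has degree one and is fixed by $\fS_5$. Thus $(\PP^4)^5/\mathrm{O}_5(\CC)$ is $\fS_5$-birational to $\PP^9\times\mathbb{A}^1$, where $\fS_5$ permutes the coordinates of $\PP^9$ and acts trivially on $\mathbb{A}^1$. The no-name lemma over $\mathcal{M}_{0,5}$ gives rationality.

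\smallskip
\emph{The case $a=1$.} Write $v=(\alpha,\beta,\gamma)\in\cO(1)\oplus\cO^3\oplus\cO(-1)$, with $\langle v,v\rangle=2\alpha\gamma+\beta\cdot\beta$. A general point of $\PP(\cV_{t_i})$ has a unique representative $v_i\in\cV(1)_{t_i}$ with $\gamma=1$. It is described by the free coordinates
\[
\beta_i\in\CC^3\otimes\cO(1)_{t_i},\qquad n_i=\langle v_i,v_i\rangle\in\cO(2)_{t_i}.
\]
The isometry group of $\cV$ is $(\CC^3\otimes H^0(\cO(1)))\rtimes(\mathrm{O}_3(\CC)\times\CC^*)$. Its unipotent radical translates the $\beta_i$ and fixes the $n_i$. The group $\mathrm{O}_3(\CC)$ acts on the factor $\CC^3$, and $\CC^*$ acts with weight one on $\beta_i$ and weight two on $n_i$. Over the space of five distinct ordered points of $\PP^1$, consider the vector bundles of ranks three and five with fibres
\[
F_1=\Big(\bigoplus_i\cO(1)_{t_i}\Big)\Big/H^0(\cO(1)),\qquad F_2=\bigoplus_i\cO(2)_{t_i}.
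\]
The quotient of $\CC^3\otimes F_1$ by $\mathrm{O}_3(\CC)$ is $\Sym^2F_1$. So the quotient of $\PP(\cV)^5$ by the isometry group is birational to $\PP(\Sym^2F_1\oplus F_2)$. The bundle $\Sym^2F_1\oplus F_2$ is linearized for $\mathrm{PGL}_2(\CC)\times\fS_5$, which acts generically freely on $(\PP^1)^5$. By the no-name lemma, $\Sym^5\PP(\cV)/H$ is birational to $\mathcal{M}_{0,5}/\fS_5\times\PP^{10}$, which is rational.
\end{proof}

\end{document}
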